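\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1in]{geometry}

\def\ucr#1{{\text{\rm cr}(#1)}}
\def\pcr#1{{\text{\rm pcr}(#1)}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{problem}[theorem]{Problem}

\begin{document}
\title{Crossing numbers and pair crossing numbers}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The pair crossing number $\pcr{G}$ is the least number of pairs of edges that cross in a drawing of $G$, where a pair counts once however often it crosses. It is a long standing problem whether the crossing number $\ucr{G}$ is at most linear in $k=\pcr{G}$. The best published bound is $O(k^{3/2})$. We show that $\ucr{G}=O(k\log\log k)$.

We also prove the linear bound for drawings whose crossing pairs are spread evenly over the edges: if $G$ has a drawing in which every edge is crossed by at most $\Delta$ other edges, each of them any number of times, then $\ucr{G}=O(\Delta|E(G)|)$.
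\end{abstract}

\section{Introduction}

The \emph{crossing number} $\ucr{G}$ of a graph $G$ is the least number of crossing points in a plane drawing of $G$. The \emph{pair crossing number} $\pcr{G}$ is the least number of pairs of edges that cross. Clearly $\pcr{G}\le\ucr{G}$.

For decades the central problems on crossing numbers were the conjectures of Zarankiewicz on $K_{m,n}$ and of Hill on $K_n$. Balogh, Layman, Lidick\'y, Pfender, Salazar, Spiro and Volec~\cite{Balogh} used flag algebras to reach asymptotically $0.969$ of the conjectured value for $K_{n,n}$ and $0.9899$ for $K_n$. Proofs of both conjectures were recently released by OpenAI~\cite{OpenAI}. The method of~\cite{Balogh} works with good drawings, in which two edges cross at most once, and for $K_{n,n}$ it records only which pairs of edges cross. Schaefer and \v{S}tefankovi\v{c}~\cite{SS26} showed that the values of Zarankiewicz and Hill are also the pair crossing numbers of these graphs.

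For a general graph it is much less clear what the crossing pairs of a drawing say about the crossing number. Removing a double crossing in the usual way may create many new crossing pairs, and avoiding new pairs may require exponentially many crossings~\cite{KM91}. Mohar (see~\cite{KM04}) and Pach and T\'oth~\cite{PT} asked whether $\ucr{G}$ and $\pcr{G}$ are always equal; see~\cite{Survey} for the history. We study the quantitative form of their question.

\begin{problem}\label{prob:linear}
Is $\ucr{G}=O(\pcr{G})$?
\end{problem}

Let $k=\pcr{G}$. Pach and T\'oth~\cite{PT} proved that $\ucr{G}\le 2k^2$. Valtr~\cite{Valtr} improved this to $O(k^2/\log k)$, and T\'oth~\cite{Toth08} to $O(k^2/\log^2k)$. T\'oth~\cite{Toth13} then brought in separators of string graphs and obtained $O(k^{7/4}\log^{3/2}k)$. Better separators led to $O(k^{3/2}\log^2k)$ by Matou\v{s}ek~\cite{Matousek} and to $O(k^{3/2}\log k)$ by Karl and T\'oth~\cite{KT}. The best published bound is the following.

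\begin{theorem}[Sol\'e Pi~\cite{SolePi}]
If $\pcr{G}=k$, then $\ucr{G}=O(k^{3/2})$.
\end{theorem}

We do not settle Problem~\ref{prob:linear}, but we come within a doubly logarithmic factor of it.

\begin{theorem}\label{thm:loglog}
If $\pcr{G}=k\ge 4$, then $\ucr{G}=O(k\log\log k)$.
\end{theorem}

The extra factor disappears if no edge is in many more crossing pairs than the average edge.

\begin{theorem}\label{thm:regular}
If $G$ has a drawing in which every edge is crossed by at most $\Delta$ other edges, then $\ucr{G}=O(\Delta|E(G)|)$.
\end{theorem}

This is tight up to the constant, as $K_n$ shows. Both results come from one inequality. Let $G^D$ be a drawing of $G$ with $k\ge1$ crossing pairs, and let $d(a)$ be the number of edges that cross the edge $a$ in $G^D$. For $i\ge0$ let
\[
p_i:=\frac1{2k}\sum_{a:\ 2^i\le d(a)<2^{i+1}}d(a),
\qquad\text{and let}\qquad
H(G^D):=\sum_{i:\ p_i>0}p_i\log\frac1{p_i}
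\]
be the entropy of this probability distribution.

\begin{theorem}\label{thm:entropy}
There is an absolute constant $C$ such that $\ucr{G}\le C\,(1+H(G^D))\,k$.
\end{theorem}

So a negative answer to Problem~\ref{prob:linear} would need drawings in which the numbers $d(a)$ are spread over unboundedly many scales.

The proof minimizes a potential in which a pair of edges pays in full for its first few crossings and only logarithmically for the others. We reroute all the edges that cross an edge $a$ many times so that they run along $a$. On average over $a$, the fully paid crossings that they gain are balanced by those that they lose. This already gives $O(k\log k)$, with a loss of $O(k)$ at each of $\log k$ scales. A second move, which bundles many nearly parallel edges, shows that each edge causes a loss at only a few scales.

Rerouting edges along other edges is a standard tool in this subject~\cite{Valtr,Toth08}, and so is redrawing inside a thin disk around an arc~\cite{SS04}. The sampling in Section~\ref{sec:rows} is modeled on the probabilistic proof of the crossing lemma and on Sz\'ekely's version for multigraphs~\cite{Szekely}. Apart from Euler's formula, the only result we use is the Hanani--Tutte theorem~\cite{Hanani,Tutte}: a graph is planar if it has a drawing in which every two edges without a common endvertex cross an even number of times.

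Section~\ref{sec:setup} sets up the potential. Sections~\ref{sec:spans} and~\ref{sec:rows} analyze the two moves, and Section~\ref{sec:general} contains the proofs of Theorems~\ref{thm:loglog}, \ref{thm:regular} and~\ref{thm:entropy}.

\subsection{Notes on AI}
The proofs and the text were produced by an AI model. No step relies on a computer calculation.

\subsection{Notation}
In a drawing, edges are simple arcs with no vertex in their interior. Two edges have finitely many common interior points, each such point is a proper crossing, and no three edges cross at one point. We orient every edge, regard its closed subarcs as intervals, and speak of left and right. Intervals on different edges are regarded as disjoint. We write $\log$ for the logarithm to base $2$.

The drawing $G^D$ is fixed from now on. The numbers $k$ and $d(a)$ always refer to $G^D$, even when other drawings are discussed.

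\section{Colored Drawings}\label{sec:setup}

\subsection{General Setup}

A \emph{colored drawing} is a drawing of $G$ in which every crossing is red or black, and two edges have a red crossing only if they cross in $G^D$. Let $M:=2^{16}$ and
\[
\varphi(x):=\begin{cases}x&\text{if }0\le x\le M,\\ M+\frac M2\ln\frac xM&\text{if }x\ge M.\end{cases}
\]
This function is increasing and concave, and hence subadditive. Consider a pair of edges with $n$ black crossings. If it also has a red crossing, then the pair is \emph{red} and its \emph{cost} is $M+\varphi(M+n)$. Otherwise its cost is $\varphi(n)$, and the pair is \emph{heavy} if $n\ge M$ and \emph{light} if $n<M$. Red and heavy pairs are \emph{active}; they cost at least $M$. A crossing of a light pair is a \emph{light crossing}.

Suppose that some crossings of a pair are deleted and $j$ black crossings are added.
\begin{itemize}
\item[(P1)] The deletion does not increase the cost, and the addition increases it by at most $\varphi(j)\le j$. For a light pair, each deleted crossing decreases the cost by $1$.
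\item[(P2)] For an active pair, the total increase is at most $j/2$. It is at most $j/2-M/4$ if the pair is red and loses all its red crossings, or if it is heavy and loses at least half of its crossings.
\end{itemize}
Property (P1) is clear. Property (P2) follows from $\varphi(x)\le\varphi(z)+\frac{M}{2z}(x-z)$, which holds for $z\ge M$ and $x\ge0$. Take $z=M+n$ for a red pair and $z=n$ for a heavy one.

For an active pair $\{a,b\}$, the \emph{span} $I_b(a)$ is the smallest interval of $b$ that contains all crossings with $a$. For a red pair, the \emph{red span} $J_b(a)\subseteq I_b(a)$ is the smallest interval that contains the red ones. Let $\mathcal I$ and $\mathcal J$ be the families of all spans and of all red spans. For a family $\mathcal A$ of intervals, let $\iota(\mathcal A)$ be the number of ordered pairs of intersecting members, including the pairs $(A,A)$. Put
\[
F:=\iota(\mathcal I)\qquad\text{and}\qquad R:=\iota(\mathcal J)\le F.
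\]
For $r>0$, the \emph{potential} of a colored drawing is
\[
\Phi_r:=(\text{total cost of all pairs})+R/r.
\]
It takes finitely many values below any bound, so it has a minimum over all colored drawings. A colored drawing that attains the minimum is \emph{$r$-optimal}. If $F=0$, then all pairs are light and $\Phi_r$ is the number of crossings.

\subsection{Redrawing}

Let $T$ be a tree in the plane that avoids the vertices and crossings of a colored drawing and meets its edges in finitely many transversal crossings. A \emph{system of caps} is a family of pairwise disjoint intervals of edges such that both ends of each interval lie on $T$, and every point where an edge meets $T$ belongs to one of the intervals. A cap may be a single point. The \emph{path} of a cap is the path of $T$ between its ends.

\begin{lemma}\label{lem:redraw}
Given a system of caps, $G$ can be redrawn so that all crossings on the caps disappear, the surviving crossings keep their order along each edge, and the only new crossings are at most one for every two caps with intersecting paths, between the edges of these two caps.
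\end{lemma}
\begin{proof}
Take a thin closed neighborhood $U$ of $T$. It is a disk, and the edges meet it in short arcs across $T$. Extend each cap at both ends to the boundary of $U$. Identify $U$ with a round disk and replace every extended cap by the straight chord between its ends, avoiding triple points. Two chords cross at most once. If two caps have disjoint paths, then their ends can be joined by disjoint arcs in $U$, so their chords do not cross. Finally, cut out any loops of edges that now cross themselves. This only deletes crossings.
\end{proof}

New crossings are always colored black. Therefore Lemma~\ref{lem:redraw} never increases $R$.

\subsection{Intervals}

Two intervals are \emph{staggered} if they intersect and neither contains the other.

\begin{lemma}\label{lem:intervals}
Let $\mathcal A$ and $\mathcal B$ be finite nonempty families of intervals.
\begin{itemize}
\item[(a)] At most $2\sqrt{\iota(\mathcal A)\iota(\mathcal B)}$ pairs $(A,B)\in\mathcal A\times\mathcal B$ are staggered.
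\item[(b)] At least $\iota(\mathcal A)^2/(8|\mathcal A|)$ triples $(K,A,A')\in\mathcal A^3$ satisfy $\emptyset\ne A\cap A'\subseteq K$.
\end{itemize}
\end{lemma}
\begin{proof}
(a) Form the bipartite graph of the staggered pairs $AB$ in which $A$ starts first. All neighbors of $A$ contain the right end of $A$, so each of them meets at least $\deg A$ members of $\mathcal B$. Summing over the edges of this graph gives $\sum_{AB}\deg A/\deg B\le\iota(\mathcal B)$. In the same way $\sum_{AB}\deg B/\deg A\le\iota(\mathcal A)$. By the Cauchy--Schwarz inequality the graph has at most $\sqrt{\iota(\mathcal A)\iota(\mathcal B)}$ edges. The pairs in which $B$ starts first are symmetric.

(b) Let $\beta(A)$ be the number of members that contain the left end of $A$. Then $\iota(\mathcal A)\le2\sum_A\beta(A)$. If $K$ and $A'$ are two such members and $K$ does not end before $A'$, then $A\cap A'\subseteq K$. This gives at least $\frac12\sum_A\beta(A)^2\ge\iota(\mathcal A)^2/(8|\mathcal A|)$ triples.
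\end{proof}

We will use part (b) together with the following observation.
\begin{itemize}
\item[(P3)] Let $J$ and $J'$ be intersecting red spans. If all red crossings in $J\cap J'$ disappear, then the pair $(J,J')$ no longer contributes to $R$.
\end{itemize}
Indeed, either one of the two red spans vanishes, or what is left of them lies on opposite sides of $J\cap J'$.

A span $I_b(a)$ \emph{covers} a span $I_b(c)$ if $\{b,c\}$ is red and $J_b(c)\subseteq I_b(a)$, or if $\{b,c\}$ is heavy and $I_b(a)$ contains at least half of its crossings. A span covers every span that it contains, including itself. Let $X$ be the number of ordered pairs of spans in which the first covers the second.

\begin{lemma}\label{lem:cover}
Every colored drawing satisfies $F\le64X+1024R$.
\end{lemma}
\begin{proof}
Split each span into two closed \emph{halves}, at a red crossing if its pair is red and at a median crossing if its pair is heavy. Let $U$ be the number of ordered pairs $(I,I')$ of spans such that $I$ contains a half of $I'$.

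Suppose that the right halves of $I$ and $I'$ intersect. Then one of the spans, say $I$, contains the splitting point of the other. If $I$ also contains an end of $I'$, then it contains a half of $I'$. Otherwise $I\subseteq I'$. So the family of right halves has $\iota\le2U$, and so does the family of left halves. At most $2U$ pairs consisting of a left half and a right half are nested, and by Lemma~\ref{lem:intervals}(a) at most $4U$ are staggered. Hence $F\le2U+2U+2\cdot6U=16U$.

Now let $I$ contain a half of $I'$. If the pair of $I'$ is heavy, then $I$ covers $I'$. If it is red, then $I$ meets its red span $J'$. In this case $I$ covers $I'$, or $I'$ covers $I$, or $I$ and $J'$ are staggered. Therefore $U\le2X+2\sqrt{FR}$, and
\[
F\le32X+32\sqrt{FR}\le32X+F/2+512R.\qedhere
\]
\end{proof}

\section{Overlapping Spans}\label{sec:spans}

The goal of this section is to show that few spans intersect in an optimal drawing.

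\begin{lemma}\label{lem:overlap}
There is an absolute constant $C_1\ge1$ with the following property. Let $r>0$ and $Q\ge1$. Consider an $r$-optimal drawing, let $P:=\Phi_r+k$, and let $y$ be the number of red pairs $\{a,b\}$ with $d(a),d(b)>r/Q^2$. Then
\[
F\le C_1r\,(y+P/Q).
\]
If $r<1$, then $F\le C_1ry$.
\end{lemma}
\begin{proof}
Call an edge $a$ \emph{small} if $d(a)\le r/Q^2$. Put a red span $J_b(a)$ in $\mathcal J_0$ if $b$ is small, in $\mathcal J_1$ if $a$ is small and $b$ is not, and in $\mathcal J_2$ otherwise. Let $R_i:=\iota(\mathcal J_i)$. We have $|\mathcal J_1|\le k$, $|\mathcal J_2|=2y$ and
\begin{equation}\label{eq:R0}
R_0\le\sum_{a\text{ small}}d(a)^2\le 2rk/Q^2.
\end{equation}
At most $X$ pairs in $\mathcal J_1\times\mathcal J_2$ are nested, and at most $2\sqrt{R_1R_2}\le R_1+R_2$ are staggered. So $R\le R_0+3R_1+3R_2+2X$, and Lemma~\ref{lem:cover} gives
\begin{equation}\label{eq:F}
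F\le2^{12}(X+R_0+R_1+R_2).
\end{equation}

For an edge $a$, let $T_a$ be an arc that runs close alongside $a$, crosses the edges next to the crossings of $a$, and meets them nowhere else. We apply Lemma~\ref{lem:redraw} to $T_a$ in two ways. Every move is applied separately to the given optimal drawing, so none of them decreases $\Phi_r$.

\medskip\noindent\emph{The red move at $a$.}
For each red pair $\{a,b\}$, take the cap of $b$ between the two points of $T_a$ next to the ends of $J_b(a)$. Every remaining point where an edge meets $T_a$ is next to a black crossing of $a$, and forms a cap by itself. At most two red crossings of $a$ and $b$ survive the redrawing. We color them black, which does not increase the cost of $\{a,b\}$.

Let $\mu(a)$ be the total cost of the pairs that contain $a$. At most $\min\{d(a),\mu(a)\}$ caps come from red pairs. Each of them gets at most one new crossing with each of the others. By (P1), its new crossings with the remaining caps cost at most $\mu(a)$. So the total cost increases by at most $2d(a)\mu(a)$.

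The move leaves no red crossing in $J_b(a)$, for every $b$. By (P3) and Lemma~\ref{lem:intervals}(b), the decreases of $R$ in the red moves at the small edges add up to at least $R_1^2/(8k)$. Since $\sum_a\mu(a)\le2\Phi_r$, we obtain $R_1^2/(8kr)\le4r\Phi_r/Q^2$. Hence
\begin{equation}\label{eq:R1}
R_1\le6rP/Q.
\end{equation}

\medskip\noindent\emph{The full move at $a$.}
For each active pair $\{a,b\}$, take the cap of $b$ from its first to its last point on $T_a$. Each light crossing of $a$ gives a cap that is a single point. At most two crossings of $a$ and $b$ survive, and we color them black. All other crossings in $I_b(a)$ disappear. We add up the changes of $\Phi_r$ over all edges $a$, using (P1) and (P2). There are four contributions.

First, the new crossings between two caps that come from active pairs cost at most $F$ in total.

Second, consider a light crossing $z$ of edges $a$ and $c$. Let
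\[
A_z:=\{b: z\in I_a(b)\}\qquad\text{and}\qquad C_z:=\{b:z\in I_c(b)\}.
\]
In the move at $a$, the crossing $z$ gives rise to at most one new crossing of $c$ with each $b\in A_z$. This costs at most $1$. If also $b\in C_z$, then $\{b,c\}$ is active, and it costs at most $1/2$. The move at $c$ is symmetric. Thus the new crossings that arise from $z$ cost at most
\[
|A_z|+|C_z|-|A_z\cap C_z|=|A_z\cup C_z|.
\]
On the other hand, $z$ is deleted in the move at every $b\in A_z\cup C_z$, and this saves $1$ each time. So the total contribution of $z$ is at most $0$.

Third, if $I_b(a)$ covers $I_b(c)$, then the move at $a$ saves $M/4$ on the pair $\{b,c\}$. For $c\ne a$ this is (P2), and for $c=a$ the cost falls from at least $M$ to at most $2$. The same move and pair arise in this way at most twice. So these savings add up to at least $MX/8=2^{13}X$.

Fourth, by (P3) and Lemma~\ref{lem:intervals}(b), the decreases of $R$ add up to at least $R_2^2/(16y)$. We read this as $0$ if $y=0$.

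Altogether $0\le F-2^{13}X-R_2^2/(16yr)$. Combining this with \eqref{eq:F}, we get
\[
F\le2^{13}(R_0+R_1)+2^{13}R_2-\frac{R_2^2}{16yr}\le2^{13}(R_0+R_1)+2^{28}ry.
\]
The first claim follows from \eqref{eq:R0} and \eqref{eq:R1}. If $r<1$, then small edges are in no red pairs, so $R_0=R_1=0$.
\end{proof}

\section{Parallel Rows}\label{sec:rows}

Next we show that in an optimal drawing the edges with large $d(a)$ have lost most of their red pairs with each other.

\begin{lemma}\label{lem:rows}
There is an absolute integer constant $Q_0$ with the following property. Let $r\ge1$ and $Q\ge Q_0$ be integers, and let $L:=Q^{53}r$. Call an edge $a$ \emph{big} if $d(a)>L$, and let $n$ be the number of big edges. Consider an $r$-optimal drawing and let $P:=\Phi_r+k$. Then at most $P/Q+Ln$ red pairs consist of two big edges.
\end{lemma}
\begin{proof}
Suppose that there are $Y>P/Q+Ln$ such pairs. We will find many edges that run between the same two short arcs, and decrease the potential by letting them all follow one of them. All estimates below hold for $Q$ sufficiently large in terms of $M$ and $C_1$. By Lemma~\ref{lem:overlap} we have $F\le2C_1rP$. Put
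\[
s:=Q^{50}r,\qquad h:=s/Q^{22},\qquad t:=Q^2.
\]

\medskip\noindent\emph{Step 1: pieces and cells.}
For each of the $Y$ pairs choose one red crossing, and call it a \emph{contact} on both edges of the pair. On each big edge choose consecutive disjoint intervals, called \emph{pieces}, with exactly $s$ contacts each, such that no crossing lies at an end of a piece or between consecutive pieces. Group them into \emph{segments} of $3t$ consecutive pieces. We can do this so that fewer than $3ts$ contacts of each edge are left over, which is at most $3tsn\le3Y/Q$ in total. Let $N$ be the number of pieces. Then $Y\le Ns$, and so $P\le QNs$.

A piece is \emph{deep} if one of its points lies in more than $h$ spans, and \emph{shallow} otherwise. Let $x$ be such a point of a deep piece $p$. At least $s/2$ contacts of $p$ lie on one side of $x$, where $x$ itself is allowed. If $h/2$ of the spans through $x$ reach the end of $p$ on that side, then they meet the spans of all these contacts. Otherwise $h/2$ of them end in $p$, and they meet each other. In both cases there are at least $h^2/4$ intersecting pairs $(I,I')$ of spans such that $I$ has its contact or an end in $p$. Hence the number of deep pieces is at most $12F/h^2\le Q^{-4}N$.

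The \emph{weight} $W(p)$ of an interval $p$ is the number of light crossings on $p$ plus the number of spans that meet $p$. A span that meets $p$ starts in $p$ or contains the left end of $p$. So the shallow pieces have total weight at most $2P+hN\le3QNs$.

Let $p$ be a shallow piece of an edge $b$. An edge $c$ is \emph{wild} for $p$ if $\{b,c\}$ is active, $I_b(c)$ meets $p$, and $I_c(b)$ meets at least two shallow pieces. Let $\nu(I)$ be the number of shallow pieces that meet a span $I$. Then $\sum_I\max\{\nu(I)-1,0\}\le hN$. In particular at most $hN$ spans have $\nu\ge2$. It follows that there are at most $2hN$ pairs $(p,c)$ in which $c$ is wild for $p$.

A piece is \emph{good} if it is shallow, has weight at most $Q^5s$, and has at most $Q^4h$ wild edges. At most $6Q^{-4}N$ pieces are not good. A \emph{cell} is a good piece of weight at most $300Qs$. At most $0.011N$ pieces are not cells.

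One of the $Y$ pairs is \emph{short} if each of its two spans is contained in a cell, and then its contacts are called short too. A cell has at most $2h$ contacts whose spans leave it. So the number of pairs that are not short is at most
\[
3Y/Q+0.011Ns+2hN\le0.012Ns.
\]
A segment is \emph{usable} if all its pieces are good, and its first $t$ pieces and its last $t$ pieces each contain at least $ts/2$ short contacts. The number of usable segments is at least
\[
\frac N{3t}-6Q^{-4}N-\frac{0.024Ns}{ts/2}\ge\frac N{4t}.
\]

\medskip\noindent\emph{Step 2: rows.}
Take a usable segment, on an edge $b$. Take a short contact $x$ in its first $t$ pieces and a short contact $x'$ in its last $t$ pieces. Let $a$ and $a'$ be the edges that cross $b$ at $x$ and $x'$; they are distinct. Let $\alpha\supseteq I_a(b)$ and $\alpha'\supseteq I_{a'}(b)$ be the corresponding cells. The interval of $b$ from $x$ to $x'$ is a \emph{row} with \emph{anchors} $\alpha$ and $\alpha'$ if
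\begin{itemize}
\item[(R1)] $a'$ is not wild for $\alpha$, and $a$ is not wild for $\alpha'$, and
\item[(R2)] the pair $\{a,a'\}$ is light, or $x\notin I_a(a')$ and $x'\notin I_{a'}(a)$.
\end{itemize}
For a given $x$, the conditions on $\alpha$ and $x$ exclude at most $Q^4h+h$ choices of $x'$, and symmetrically. So each usable segment has at least $t^2s^2/5$ rows, and there are at least $Nts^2/20$ rows in total. Rows with the same two anchors lie on different edges, because a pair has only one contact.

We claim that some $s/Q^{14}$ rows have the same two anchors. Suppose not. \emph{Sample} every edge with probability $\pi:=Q^{13}/s$ and \emph{mark} every cell with probability $\kappa:=Q^{-26}$, all independently. A cell is \emph{chosen} if it is marked and its edge is sampled. A row is \emph{chosen} if its edge is sampled and both anchors are chosen. The expected number of chosen cells is at most $N\pi\kappa$. The expected number of chosen rows is at least
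\[
\frac{Nts^2}{20}\,\pi^3\kappa^2=\frac t{20}\,N\pi\kappa.
\]

The \emph{trace} of a row is the plane set formed by its segment, including the gaps between the pieces, and its two anchors. A chosen row is \emph{spoiled} if another chosen row has the same anchors, or if its trace meets the trace of a chosen row that shares no anchor with it. Fix a row, with the notation above, and condition on it being chosen. We bound the probability that it is spoiled.
\begin{itemize}
\item Another row with the same anchors is chosen with probability at most $\pi s/Q^{14}=1/Q$.
\item None of $a,a',b$ is wild for one of the $3t+2$ pieces of the trace, by (R1) and because the two contacts are short. So an edge that is wild for one of these pieces is sampled with probability at most $(3t+2)Q^4h\pi\le4Q^{-3}$.
\item Let $\mathcal N$ be the set of good pieces that belong to the trace or cross it, and do not lie on such a wild edge. Each piece $p$ of the trace is crossed by at most $W(p)$ members of $\mathcal N$, so $|\mathcal N|\le Q^8s$. At most $3t+2+2M$ members lie on $a$, $a'$ or $b$. So the expected number of members of $\mathcal N$ on sampled edges is at most $2Q^{21}$. The probability that one of them is a chosen cell other than $\alpha$ and $\alpha'$ is at most $2Q^{21}\kappa=2Q^{-5}$.
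\item Given that the edge of a member of $\mathcal N$ is sampled, consider the rows in its segment that have neither $\alpha$ nor $\alpha'$ as an anchor. The expected number of these rows that are chosen is at most $(\kappa(ts\pi+3))^2\le4Q^{-22}$. Over all of $\mathcal N$, such a row is chosen with probability at most $8/Q$.
\end{itemize}
If none of these four events occurs, then the row is not spoiled. Hence the expected number of unspoiled chosen rows is at least $\frac t{40}N\pi\kappa>3N\pi\kappa$.

On the other hand, the unspoiled chosen rows are the edges of a simple graph on the chosen cells. Place each vertex at a point of its cell and draw each edge inside its trace. Edges without a common endvertex are then disjoint, and they remain so after a small perturbation into a drawing. By the Hanani--Tutte theorem the graph is planar, so it has at most three times as many edges as vertices. This contradiction proves the claim.

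\medskip\noindent\emph{Step 3: bundling.}
Take $s/Q^{14}$ rows with the same anchors $\alpha\subseteq a$ and $\alpha'\subseteq a'$. By (R2), their contacts on $\alpha$ lie in at most $M$ intervals of $\alpha$ that do not meet $a'$. Put $q:=s/Q^{15}$. One of these intervals, say $\alpha^*$, has in its interior the contacts of $q+1$ of the rows. Call these rows $\rho_0,\dots,\rho_q$, where $\rho_0$ has the least weight, and call their edges $b_0,\dots,b_q$.

Let $\rho$ be a subarc of $\rho_0$ that joins $\alpha^*$ to $\alpha'$ and is otherwise disjoint from both. Then $\alpha^*\cup\rho\cup\alpha'$ is a tree in the shape of the letter H. Push $\alpha^*$ and $\alpha'$ slightly towards $\rho$, and push $\rho$ slightly to one side. We obtain a tree $T$ made of three arcs. It meets the edges exactly next to the crossings on $\alpha^*$, on $\alpha'$ and in the interior of $\rho$.

For $1\le i\le q$, take the \emph{long} cap of $b_i$ from its first to its last point on $T$. For every other edge $c$, go through the three arcs in turn. If $c$ forms an active pair with the edge that the arc runs along, consider the points of $c$ on this arc that are not yet in a cap. If there are any, the smallest interval of $c$ that contains them becomes a cap, and it replaces the earlier caps inside it. Finally, each remaining point is next to a light crossing and forms a cap by itself. The number of caps that are not long is at most
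\[
B:=W(\rho_0)+600Qs\le Q^8s.
\]
The path of each of them lies in one of the three arcs, and it is a single point or runs along a span. Such paths on different arcs are disjoint. All pieces involved are shallow, so at most $hB$ pairs of these paths intersect. Thus Lemma~\ref{lem:redraw} creates at most $hB+q(B+q)$ new crossings.

The redrawing deletes all crossings in the interiors of $\rho_1,\dots,\rho_q$. Fix $i\ge1$. Among the objects counted by $W(\rho_i)$, ignore the at most $2h$ spans that contain an end of $\rho_i$. Ignore also the at most $Mq$ objects that involve another of the edges $b_1,\dots,b_q$. Each remaining light crossing saves $1$. Each remaining span saves at least $M\ge2$, since its pair loses all its crossings. At least $ts-2h-q$ spans remain, because $\rho_i$ contains $t$ whole pieces. Savings for different $i$ concern different pairs. So by (P1) the potential changes by at most
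\begin{align*}
hB+q(B+q)-\sum_{i=1}^q\bigl(W(\rho_i)+ts-4h-(M+1)q\bigr)
&\le hB-q\bigl(ts-600Qs-4h-(M+2)q\bigr)\\
&\le\frac{s^2}{Q^{14}}-\frac{s^2}{2Q^{13}}<0.
\end{align*}
This contradicts the optimality of the drawing.
\end{proof}

\section{General Drawings}\label{sec:general}

We now let $r$ decrease through the powers of two and follow the minimum of the potential.

\begin{proof}[Proof of Theorem~\ref{thm:entropy}]
For an integer $j$, let $P_j:=k+\min\Phi_{2^j}$. If all crossings of $G^D$ are colored red, then the total cost is $2Mk$ and $R\le\sum_ad(a)^2\le2k^2$. Hence $P_j\le(2M+2)k$ whenever $2^j\ge2k$. Evaluating $\Phi_{2^{j-1}}$ on a $2^j$-optimal drawing gives
\begin{equation}\label{eq:step}
P_{j-1}\le P_j+R/2^j\le P_j+F/2^j,
\end{equation}
where $R$ and $F$ refer to that drawing.

For $j\ge0$ let
\[
Q_j:=Q_0\left\lceil\min_{i:\ p_i>0}\frac{2^{|i-j|/200}}{p_i}\right\rceil
\qquad\text{and}\qquad
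S_j:=\sum_{a:\ d(a)>2^j/Q_j^2}\min\{d(a),\,2^jQ_j^{53}\}.
\]
Apply Lemmas~\ref{lem:overlap} and~\ref{lem:rows} with $r=2^j$ and $Q=Q_j$. An edge $a$ is in at most $d(a)$ red pairs, so Lemma~\ref{lem:rows} gives $y\le S_j+P_j/Q_j$. By Lemma~\ref{lem:overlap} and \eqref{eq:step},
\begin{equation}\label{eq:rec}
P_{j-1}\le(1+2C_1/Q_j)\,P_j+C_1S_j.
\end{equation}
The product of the factors in \eqref{eq:rec} is bounded by an absolute constant, because
\[
\sum_{j\ge0}\frac1{Q_j}\le\sum_ip_i\sum_{j\ge0}2^{-|i-j|/200}=O(1).
\]

To bound $\sum_jS_j$, fix an edge $a$ with $2^i\le d(a)<2^{i+1}$ and put $\lambda_i:=\log(2Q_0/p_i)\ge1$. Then $\log Q_j\le\lambda_i+|i-j|/200$. If $a$ contributes to $S_j$, then $j-i<1+2\lambda_i+|i-j|/100$, so $j\le i+O(\lambda_i)$. For $j\le i$ its contribution is at most
\[
d(a)\min\bigl\{1,\,2^{53\lambda_i-(i-j)/2}\bigr\}.
\]
So $a$ contributes $O(\lambda_id(a))$ in total. Summing over the edges gives
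\[
\sum_{j\ge0}S_j=O\Bigl(k\sum_{i:\ p_i>0}p_i\lambda_i\Bigr)=O\bigl((1+H(G^D))\,k\bigr).
\]
By \eqref{eq:rec}, the same bound holds for $P_{-1}$.

For $j<0$, the second part of Lemma~\ref{lem:overlap} gives $F\le C_12^jy$. As $y\le k$, inequality \eqref{eq:step} yields $P_{j-1}\le P_j+C_1k$. After a constant number of steps we reach an index $j$ with $C_12^j<1$. Since $y\le F$, a $2^j$-optimal drawing then has $F=0$. Its number of crossings equals its potential, so $\ucr{G}\le P_j=O((1+H(G^D))k)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:loglog}]
Take a drawing $G^D$ with $k=\pcr{G}$ crossing pairs. Since $d(a)\le k$ for every edge $a$, at most $1+\log k$ of the numbers $p_i$ are positive. Hence $H(G^D)\le\log(1+\log k)$, and Theorem~\ref{thm:entropy} applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:regular}]
Let $G^D$ be the given drawing, which we may assume has a crossing, and let $e:=|E(G)|$. Put $k_i:=2kp_i$. Then $k_i\le2^{i+1}e$, and $k_i=0$ if $2^i>\Delta$. Also $2k\le\Delta e$. The function $x\log(8\Delta e/x)$ is increasing for $0<x\le2\Delta e$. Therefore
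\[
2k\,(1+H(G^D))=\sum_{i:\ k_i>0}k_i\log\frac{4k}{k_i}
\le\sum_{i:\ 2^i\le\Delta}2^{i+1}e\log\frac{4\Delta}{2^i}=O(\Delta e),
\]
and Theorem~\ref{thm:entropy} applies.
\end{proof}

\section{Conclusion}

The proofs use only which pairs of edges cross in $G^D$, and they place no restriction on how often a pair crosses. The constants are very large, and we have not tried to optimize them.

Problem~\ref{prob:linear} is left open. The entropy term enters through Lemma~\ref{lem:rows}, which compares the red pairs at one scale with the whole potential. If a scale carries a fraction $p$ of the pairs, then its pairs must wait about $\log(1/p)$ steps before they can be bundled. A version of that lemma that ignores the crossings belonging to distant scales would be a natural route to the linear bound.

\end{document}
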